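\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbf Z}
\newcommand{\N}{\mathbf N}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Bp}{\mathrm{Ber}_p}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\be}{\bar\eta}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}

\title{Exact law and cube-root fluctuations of\\ `push' tagged particles for a Toom Interface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A push-tagged particle in the stationary Toom model is known to satisfy an invariance principle. We show that it is exactly a compound Poisson process, and that it is a linear function of the initial configuration up to an error of order $t^{1/3}$. No function of the initial configuration does better, except at the inflection point of the flux, where the optimal exponent is $1/4$. The same argument shows that the biased anchored Toom interface has variance of order $L^{2/3}$, as predicted by Derrida, Lebowitz, Speer and Spohn. We need neither exact solvability nor a convex flux, because monotonicity in the height function already yields a sharp Boltzmann--Gibbs estimate.
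\end{abstract}

\section{Introduction}

The Toom model is a Markov dynamics on configurations $\sigma\in\{-1,1\}^\Z$, viewed as arrangements of $+$ and $-$ particles. At rate $\lambda_\pm$, a $\pm$ particle trades places with the nearest particle of the other sign on its right. The Bernoulli measures $\Bp$, with $+$ particles at density $p$, are invariant.

Equivalently, the particle steps one site to the right and pushes the block of like particles ahead of it, while the displaced particle of the other sign fills the vacated site. Particles of equal sign then keep their order, and a particle followed in this way is called push-tagged. Let $Y_t$ be the position of the push-tagged $+$ particle started at $0$. (For a $-$ particle, interchange $\lambda_+$ with $\lambda_-$ and $p$ with $1-p$.) Crawford and De Roeck \cite[Theorem 1.1]{CD} proved that $(Y_{nt}-v_+nt)/\sqrt n$ converges to a Brownian motion with some diffusion constant $D>0$. We identify the law of $Y$, the origin of its Gaussian fluctuations, and the size of what remains once they are removed.

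Write $q=1-p$, $\eta=(1+\sigma)/2$ and $\be=\eta-p$. The flux and the relevant velocities are
\[
j(p)=\lambda_+\frac pq-\lambda_-\frac qp,\qquad v=j'(p)>0,\qquad v_+=\frac{j(p)}p,\qquad \bar v=v-v_+>0 .
\]
The second derivative $j''(p)=2\lambda_+q^{-3}-2\lambda_-p^{-3}$ vanishes for at most one $p$. Set
\[
\cV(t)=\begin{cases}t^{2/3}&\text{if }j''(p)\ne0,\\ t^{1/2}(\log t)^{1/4}\log\log t&\text{if }j''(p)=0.\end{cases}
\]
Our main result is the following.

\begin{theorem}[Law and Fluctuations of Tagged Push Particles]\label{T:main}
Let $\lambda_\pm\ge0$, not both zero, and $p\in(0,1)$. Start from $\Bp$ conditioned on $\sigma_0(0)=+$, and put
\[
R_t=Y_t-v_+t-\frac1p\sum_{-\bar vt<x\le0}\be_0(x).
\]
There are constants $c,C>0$ such that the following hold.
\begin{enumerate}[(i)]
\item $Y$ is a compound Poisson process. It jumps by $+1$ at rate $\lambda_+/q$ and by $-k$ at rate $\lambda_-q^k$, $k\ge1$. In particular the invariance principle holds with
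\[
D=\frac{\lambda_+}{q}+\lambda_-\frac{q(1+q)}{p^3}.
\]
\item For all $t\ge1$ and $r\ge0$,
\[
\PP(|R_t|\ge r)\le C\exp\big(-c\min(r^{3/2}t^{-1/2},r)\big).
\]
\item If $j''(p)\neq0$, then for large $t$
\[
ct^{2/3}\le\E\Var(Y_t\mid\sigma_0)\le\E R_t^2\le Ct^{2/3}.
\]
\item If $j''(p)=0$, then for large $t$
\[
ct/\cV(t)\le\E\Var(Y_t\mid\sigma_0)\le\E R_t^2\le C\cV(t).
\]
In particular both middle quantities are $t^{1/2+o(1)}$.
\end{enumerate}
\end{theorem}

Thus the Brownian motion of \cite{CD} is carried entirely by the initial configuration. Since $\E\Var(Y_t\mid\sigma_0)$ is the smallest mean square error of any prediction of $Y_t$ from $\sigma_0$, the exponents in (iii) and (iv) are optimal.

The method also applies to the anchored interface. This is the same dynamics on $\N=\{1,2,\dots\}$, which has a unique stationary measure $\mu_\infty$ when $\lambda_\pm>0$ \cite{DLSS,CKD}. Let $M_L=\sum_{x=1}^L\sigma(x)$, and let $p_*=\sqrt{\lambda_-}/(\sqrt{\lambda_+}+\sqrt{\lambda_-})$ be the zero of $j$.

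\begin{theorem}[The Anchored Interface]\label{T:anch}
Let $\lambda_\pm>0$. For all $L\ge1$ and $r\ge0$,
\[
\mu_\infty\big(|M_L-(2p_*-1)L|\ge r\big)\le C\exp\big(-c\min(r^{3/2}L^{-1/2},r)\big).
\]
For large $L$,
\begin{align*}
cL^{2/3}\le\Var M_L&\le CL^{2/3}&&\text{if }\lambda_+\ne\lambda_-,\\
\Var M_L&\le CL^{1/2}(\log L)^{1/4}\log\log L&&\text{if }\lambda_+=\lambda_- .
\end{align*}
\end{theorem}

The orders $L^{2/3}$ and $L^{1/2}(\log L)^{1/4}$ were predicted in \cite{DLSS,PBMH}. The best earlier bound we know of is $O(L)$, announced in \cite{CKD}. Theorem \ref{T:anch} settles the biased case. In the unbiased case our upper bound exceeds the prediction by a factor $\log\log L$, and we prove no lower bound. We also do not obtain the Tracy--Widom limit predicted in \cite{BFLS}, nor do we treat the conventionally tagged particle.

We close with a review of related work. Part (i) of Theorem \ref{T:main} is a Burke theorem, proved by time reversal as for queues \cite{Kelly} and for Hammersley's process \cite{CG}. That diffusive fluctuations are inherited from the initial state was shown for asymmetric exclusion by Ferrari and Fontes \cite{FF}. The exponent $1/3$ has been obtained without exact formulas for nearest neighbour exclusion \cite{BS}, for deposition models with a `microscopic concavity' property \cite{BKS}, and for diffusions with a convex structure \cite{LNS}. These arguments use convexity or concavity, whereas the Toom flux has an inflection point as soon as $\lambda_\pm>0$. For finite range lattice gases with general flux, Quastel and Valk\'o \cite{QV} bound the diffusivity, in a Laplace transform sense, between $t^{1/4}$ and $t^{1/2}$, and between $\log\log t$ and $\log t$ at a generic inflection point. The expected orders are $t^{1/3}$ and $(\log t)^{1/2}$.

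Our proof borrows three ideas. We follow a moving product measure as in Yau's relative entropy method \cite{Yau}. We replace local functions by block averages, as in the second order Boltzmann--Gibbs principle \cite{GJ} and in \cite{JM}. Our lower bound perturbs the exponential identity of Rains \cite{Rains} and Emrah, Janjigian and Sepp\"al\"ainen \cite{EJS}; see also \cite{LS}. The new ingredient is Lemma \ref{L:key}, which controls the replacement error by monotonicity.

\subsection{Preliminaries: Signals and Heights}

Each site $x$ carries independent Poisson clocks $N_{x,\pm}$ of rates $\lambda_\pm$. When $N_{x,\epsilon}$ rings and $\sigma(x)=\epsilon$, the spin at $x$ flips and emits an \emph{$\epsilon$-signal}. The signal runs instantly to the right through the spins equal to $\epsilon$, flips the first spin equal to $-\epsilon$, and stops there. On $\Z$ this rule defines a Markov process. It is an adapted function of the $\Bp$-distributed initial configuration and of the clocks, and it has law $\Bp$ at each time; see \cite{CKD} and \cite[Theorem 1.2]{CD}.

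An \emph{open system} is the same dynamics on $\N$, together with an \emph{input}. The input is a locally finite sequence of signals, independent of the clocks, that enter through the bond $(0,1)$. The first $N$ sites evolve autonomously, and the signals crossing $(N,N+1)$ form their \emph{output}. In the \emph{Poisson input with parameter $\alpha$}, $\pm$-signals arrive independently at rates $\lambda_\pm\e^{\pm\alpha}$. We use the notation
\[
\pi(\alpha)=\frac{\e^\alpha}{1+\e^\alpha},\qquad \psi(\alpha)=\lambda_+\e^\alpha+\lambda_-\e^{-\alpha},\qquad \theta=\log\frac pq .
\]
Note that $\pi(\theta)=p$, $\psi'=j\circ\pi$ and $\psi''=\psi$. Without an argument, $j$ and $j''$ are evaluated at $p$. Constants depend only on $\lambda_\pm$, $p$ and, where it appears, $K$.

The \emph{height} satisfies $h(x,t)-h(x-1,t)=\eta_t(x)$. The value $h(x,\cdot)$ drops by one when a $+$-signal crosses $(x,x+1)$ and rises by one when a $-$-signal does. Unless stated otherwise $h(0,0)=0$. The centred height is
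\[
\bar h(x,t)=h(x,t)-px+jt .
\]

\begin{lemma}[Comparison]\label{L:comp}
Let $h,h'$ be open systems with the same clocks, and let $a$ be real. If $h\le h'+a$ on $\{0,\dots,N\}\times\{0\}$ and on $\{0\}\times[0,T]$, then $h\le h'+a$ on $\{0,\dots,N\}\times[0,T]$.
\end{lemma}

\begin{proof}
Whatever the spin at $x$, a ring of $N_{x,+}$ replaces $h(z)$ by $\min(h(z),h(x-1)+z-x)$ for $z\ge x$. A ring of $N_{x,-}$ replaces it by $\max(h(z),h(x-1)+1)$. An input changes $h(0)$ and then projects each $h(z)$ onto $[h(0),h(0)+z]$. All these maps are monotone and commute with the addition of constants.
\end{proof}

\section{Statement of Results and the Key Lemma}

Both theorems will follow from an estimate for open systems with arbitrary initial configuration and input. We record these as the \emph{boundary data}
\[
b(\zeta)=\bar h(\zeta,0)\quad(\zeta\in\N),\qquad b(\zeta)=\bar h(0,-\zeta)\quad(\zeta\le0),
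\]
and we measure their size by $\|b\|_\delta=\sup_\zeta(|b(\zeta)|-\delta|\zeta|)\ge0$. Let
\[
Z_t=\bar h(\lfloor vt\rfloor,t),\qquad \ell(m)=(\log m)^{1/2}(\log\log m)^2,\qquad \omega(\gamma)=|j''||\gamma|^3+\gamma^4\ell(\gamma^{-2}).
\]

\begin{theorem}\label{T:quench}
Fix $K\ge1$. There are $\gamma_0,c,C>0$ such that, for all deterministic boundary data, all $t\ge0$ and $0<|\gamma|\le\gamma_0$,
\begin{equation}\label{E:up}
\E\,\e^{\gamma Z_t}\le C\exp\big(Ct\,\omega(\gamma)+|\gamma|\,\|b\|_{K|\gamma|}\big).
\end{equation}
If moreover $\gamma j''<0$, then
\begin{equation}\label{E:low}
\E\,\e^{\gamma Z_t}\ge c\exp\big(ct|\gamma|^3-|\gamma|\,\|b\|_{c|\gamma|}\big).
\end{equation}
\end{theorem}

We call random boundary data \emph{regular} if they are independent of the clocks and there is $K\ge1$ such that $\E\exp(\gamma\|b\|_{K\gamma})\le K$ for all $0<\gamma\le1/K$.

\begin{corollary}\label{C:reg}
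For regular boundary data, $t\ge1$ and $r\ge0$,
\[
\PP(|Z_t|\ge r)\le C\exp\big(-c\min(r^{3/2}t^{-1/2},r)\big).
\]
For large $t$ we have $\E Z_t^2\le C\cV(t)$ and, if $j''\ne0$, also $\E\Var(Z_t\mid b)\ge ct^{2/3}$.
\end{corollary}

\subsection{The Key Lemma}

This statement involves no dynamics. Here and in Section \ref{S:key} we write $\eta_x$ for $\eta(x)$. For $z\ge0$ let
\[
w_z=\sum_{k\ge1}\Big(\lambda_+\prod_{i=1}^k\eta_{z+i}-\lambda_-\prod_{i=1}^k(1-\eta_{z+i})\Big).
\]
This is the current of the time-reversed process, and its $\Bp$-mean is $j$. For a probability measure $\Q$ on $\{0,1\}^\N$, whose expectation we also denote by $\Q$, put
\[
d_y=\Q\big(\eta_y-\eta_{y+1}\,\big|\,\eta_x,\ x\ne y,y+1\big).
\]

\begin{lemma}\label{L:key}
Fix $K$ and let $m$ be a sufficiently large integer. Suppose that, $\Q$-almost surely,
\begin{enumerate}[(A)]
\item $|\Q(\eta_y\mid\eta_x,\ x\neq y)-p|\le Km^{-1/2}$ for all $y$;
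\item there is a fixed sign $\iota=\pm1$ such that $\iota d_y\ge-Km^{-3/2}$ for all $y$.
\end{enumerate}
For $z_0\ge0$ let $I=\{z_0,\dots,z_0+m-1\}$, $J=\{z_0+1,\dots,z_0+5m\}$ and $\cD=\sum_{y\in J}\Q(d_y^2)$. Then $m\cD\le C$ and
\[
\Big|\sum_{z\in I}\Q\big(w_z-j-v\be_{z+1}\big)\Big|\le C\big(|j''|+m^{-1/2}\ell(m)+(m\cD)^{1/2}\big).
\]
\end{lemma}

Condition (A) alone gives only the bound $Cm^{1/2}$. Condition (B) improves this to $C$. It holds when the density of $\Q$ with respect to a slowly varying product measure is monotone in the height.

\section{Time-Reversal and the Law of the Push Particle}

\subsection{The Open System}

\begin{lemma}\label{L:burke}
For the open system on $\{1,\dots,N\}$ with Poisson input of parameter $\alpha$, the measure $\mathrm{Ber}_{\pi(\alpha)}$ is stationary. The time reversal of the stationary process, signals included, is its mirror image. In particular the output is again Poisson with parameter $\alpha$.
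\end{lemma}

\begin{proof}
The reversed rate of a transition is its rate times the weight of the initial state, divided by the weight of the final state. For a $+$-signal there are four cases.
\begin{itemize}
\item If it starts and stops inside, the weight is unchanged and the reversed rate is $\lambda_+$.
\item If it is an input and stops inside, the weight gains a factor $\e^\alpha$ and the reversed rate is $\lambda_+$.
\item If it starts inside and leaves, the weight loses a factor $\e^\alpha$ and the reversed rate is $\lambda_+\e^\alpha$.
\item If it passes through, nothing changes and the reversed rate is $\lambda_+\e^\alpha$.
\end{itemize}
These are the rates of the mirror system, and the same holds for $-$-signals. In both systems the total rate in state $\sigma$ is $\psi(\alpha)+\sum_x\lambda_{\sigma(x)}$. This proves stationarity and identifies the reversal \cite[Theorem 1.13]{Kelly}. The output is the input of the mirror system, read backwards.
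\end{proof}

\subsection{The Process on $\Z$}

\begin{lemma}\label{L:Z}
For the stationary process on $\Z$, the signals crossing $(x,x+1)$ form a Poisson input with parameter $\theta$. Jointly with the initial spins on $(-\infty,x]$, this input is independent of the initial spins and clocks on $(x,\infty)$.
\end{lemma}

\begin{proof}
Take $x=0$ and fix $t$. Consider the open system on $(-N,\infty)$ with the same initial spins and clocks, and with an independent Poisson input of parameter $\theta$. By Lemma \ref{L:burke} it has the stated properties. Let $\tau_z$ be the first time at which the signals across $(z,z+1)$ differ in the two systems. It suffices to show that $\PP(\tau_0\le t)\to0$ as $N\to\infty$.

The times $\tau_z$ are nondecreasing in $z\ge-N$, since information travels to the right. Let $R=\lceil\log^2N\rceil$. Both systems have Bernoulli marginals. Hence, with probability $1-O(N\max(p,q)^R)$, the following holds in both up to time $t$: for $-N+R\le z\le0$, every signal crossing $(z,z+1)$ starts in $(z-R,z]$. On this event, if $\tau_z\le t$ then a clock in $(z-R,z]$ rings at time $\tau_z$. So $\tau_0\le t$ requires successive rings in $n=\lfloor N/R\rfloor$ consecutive blocks of $R$ sites. This has probability at most $(CRt)^n/n!$, which tends to $0$.
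\end{proof}

Thus the process on $\Z$, restricted to any interval, is the stationary open system. Applied to two open systems, the same estimate shows that they converge as $N\to\infty$. This also constructs the process on $\Z$ when one of the rates vanishes.

\subsection{An Application to the Tagged Particle}

\begin{proof}[Proof of Theorem \ref{T:main}(i)]
The tagged particle moves by $+1$ when a $+$-signal crosses $(Y,Y+1)$. It moves to $x$ when a $-$-signal runs from $x$ to $Y$. Equivalently,
\begin{equation}\label{E:level}
Y_t=\min\{x:h(x,t)\ge0\}.
\end{equation}
By Lemma \ref{L:Z}, the number of signals crossing $(x,x+1)$ up to a fixed time is almost surely $o(|x|)$. So $Y$ makes finitely many jumps in finite time.

Consider the stationary open system on a finite interval, and condition on $\sigma_s(x)=+$. Follow the push particle through $(x,s)$ in both time directions until it leaves the interval. Given $\sigma_s$, its past and future are independent. The position of the particle and the spins to its left evolve autonomously, so the conditional law of the future depends only on the spins of $\sigma_s$ to the left of $x$. By Lemma \ref{L:burke}, the past is the path of a push particle in the mirror system. Its conditional law therefore depends only on the spins to the right of $x$. Since $\sigma_s$ has a product law, past and future are independent.

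Letting the interval grow gives the same statement on $\Z$. There the law of the future increments does not depend on $(x,s)$. Now decompose according to $Y_s=x$. Given $\sigma_s(x)=+$, the event that the particle through $(x,s)$ started at $0$ belongs to its past. Summing over $x$ shows that $Y_{s+\cdot}-Y_s$ is independent of $(Y_{s'})_{s'\le s}$ and has the law of $Y$.

Hence $Y$ is a compound Poisson process, and its jump rates can be read off at time $0$. Given $\sigma_0(0)=+$, the $+$-signals cross $(0,1)$ at mean rate $\lambda_+\sum_{k\ge0}p^k=\lambda_+/q$. The $-$-signals run from $-k$ to $0$ at mean rate $\lambda_-q^k$.
\end{proof}

\section{Proof of the Key Lemma}\label{S:key}

\subsection{A Priori Bounds}

Write $\nu=\Bp$ and fix $\rho\in(\max(p,q),1)$. We use three consequences of (A). First, if $F$ does not depend on $\eta_x$, then
\begin{equation}\label{E:a1}
|\Q(\be_xF)|\le Km^{-1/2}\Q|F| .
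\end{equation}
Second, for large $m$, any prescribed pattern on $k$ sites has probability at most $\rho^k$. Third, revealing the spins one at a time shows that the marginal of $\Q$ on $n$ sites has a density whose squared $L^2(\nu)$-norm is at most $(1+K^2/(pqm))^n$. So if $F$ depends on at most $6m$ spins and $r\ge1$, then
\begin{equation}\label{E:a2}
\|F\|_{L^r(\Q)}\le C\|F\|_{L^{2r}(\nu)} .
\end{equation}

Let $S_z=\sum_{z_0<x\le z}\be_x$ for $z_0\le z\le z_0+5m+1$, and let $U=\max_z|S_z|$. By \eqref{E:a2} and Doob's inequality, $\Q(U)\le Cm^{1/2}$. The next lemma is the only place where (B) is used.

\begin{lemma}\label{L:d}
We have $\sum_{y\in J}\Q|d_y|\le Cm^{-1/2}$ and $\sum_{y\in J}\Q(|d_y|U)\le C$.
\end{lemma}

\begin{proof}
By (B),
\begin{equation}\label{E:abs}
|d_y|\le\iota d_y+2Km^{-3/2}.
\end{equation}
Let $x_1=z_0+1$ and $x_2=z_0+5m+1$. The sum $\sum_{y\in J}\Q(d_y)$ telescopes to $\Q(\be_{x_1}-\be_{x_2})=O(m^{-1/2})$. This gives the first bound.

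For the second, it suffices to replace $U$ by $T=\max_zS_z\ge0$ or by $T=\max_z(-S_z)\ge0$. Let $T_y$ be the value of $T$ after $(\eta_y,\eta_{y+1})$ is set to $(0,1)$ in the first case, or to $(1,0)$ in the second. Then $T_y\ge0$, $|T-T_y|\le1$, and $T_y$ does not depend on $\eta_y,\eta_{y+1}$. When $\eta_y\ne\eta_{y+1}$, the modification can change only $S_y$. So in that case $T_y\ne T$ forces $y$ to be the unique maximizer. This happens for at most one $y$, and therefore
\[
\sum_{y\in J}\Q(d_yT_y)=\sum_{y\in J}\Q\big((\eta_y-\eta_{y+1})T_y\big)=\Q\big((\be_{x_1}-\be_{x_2})T\big)+O(1).
\]
Flipping one spin changes $T$ by at most one. By \eqref{E:a1}, the last expectation is thus $O(1+m^{-1/2}\Q(T))=O(1)$. Multiply \eqref{E:abs} by $T_y$ and sum to get $\sum_{y\in J}\Q(|d_y|T_y)\le C$. The first bound allows us to replace $T_y$ by $T$.
\end{proof}

Since $|d_y|\le2Km^{-1/2}$ by (A), the first bound also gives $m\cD\le C$.

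\subsection{Linear and Quadratic Terms}

The terms of $w_z$ with $k>m$ contribute $O(m\rho^m)$ in total, and we drop them. For $k\le m$ we expand, grouping the monomials of degree at least three by their three rightmost factors:
\begin{align}\label{E:expand}
\prod_{i=1}^k\eta_{z+i}={}&p^k+p^{k-1}\sum_{i\le k}\be_{z+i}+p^{k-2}\sum_{i_1<i_2\le k}\be_{z+i_1}\be_{z+i_2}\\
&+\sum_{i_1<i_2<i_3\le k}p^{k-i_1-2}\chi_{z,i_1}\,\be_{z+i_1}\be_{z+i_2}\be_{z+i_3},\notag
\end{align}
where $\chi_{z,i}=\eta_{z+1}\cdots\eta_{z+i-1}$. The products of $1-\eta$ have the same expansion, with $1-\eta$, $q$, $-\be$ in place of $\eta$, $p$, $\be$. Recall that $j(p)=\sum_{k\ge1}(\lambda_+p^k-\lambda_-q^k)$. So the constant, linear and quadratic coefficients in $w_z$ add up to $j$, $v$ and $j''/2$ respectively, up to errors exponentially small in $m$.

By \eqref{E:a1}, shifting the range of summation gives
\[
\sum_{z\in I}\Q(\be_{z+i})=\sum_{z\in I}\Q(\be_{z+1})+O(im^{-1/2}).
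\]
Similarly, with $G=\sum_{z\in I}\Q(\be_{z+1}\be_{z+2})$,
\[
\sum_{z\in I}\Q(\be_{z+i_1}\be_{z+i_2})=G+O(i_2m^{-1/2}).
\]
To see this, move the second factor to the site $z+i_1+1$ one step at a time. By Lemma \ref{L:d}, each step costs at most $\sum_{y\in J}\Q|d_y|\le Cm^{-1/2}$. Then shift the range of summation.

The coefficients in \eqref{E:expand} decay exponentially in $k$. Hence the terms of degree at most two contribute $\frac12j''G+O(m^{-1/2})$ to the sum in Lemma \ref{L:key}.

We claim that $|G|\le C$. Insert, with $x=z+1$, the identity
\[
\be_{x+1}=\frac1m\sum_{i=1}^m\be_{x+i}+\sum_{i=1}^{m-1}\Big(1-\frac im\Big)(\eta_{x+i}-\eta_{x+i+1}).
\]
By \eqref{E:a1} and \eqref{E:a2}, the average contributes at most $m\cdot Km^{-1/2}\cdot Cm^{-1/2}$ to $G$. The remainder contributes
\[
\sum_{y\in J}\Q\Big(d_y\sum_{x\in I+1,\ x<y}\Big(1-\frac{y-x}m\Big)_+\be_x\Big).
\]
Summation by parts bounds the inner sum by $2U$, so Lemma \ref{L:d} proves the claim.

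\subsection{Cubic Terms}

We treat the terms in \eqref{E:expand}; those coming from $1-\eta$ are handled identically. After summing over $k$, the term indexed by $\mathbf i=(i_1,i_2,i_3)$ has a coefficient $e_{\mathbf i}$ with $|e_{\mathbf i}|\le C\rho^{i_3-i_1}$. Also $\|\chi_{z,i_1}\|_{L^r(\nu)}\le\rho^{(i_1-1)/r}$.

We spread out the three factors along a random straight line, as in the classical construction of a flow of finite energy on $\Z^3$. Let $\xi_l$, $l=1,2,3$, be independent and uniform on $[l-1,l]$, and put
\[
X_l(\tau)=z+i_l+\lfloor\tau\xi_l\rfloor,\qquad 0\le\tau\le m .
\]
Then $X_1<X_2<X_3$ throughout, all positions lie in $J$, and almost surely one coordinate moves at a time. Telescope $\chi_{z,i_1}\be_{X_1}\be_{X_2}\be_{X_3}$ along this path and average over $\xi$.

At $\tau=m$ we obtain $\chi_{z,i_1}$ times three averages of $\be$ over disjoint blocks of length $m$. By \eqref{E:a2}, this has $\Q$-expectation $O(\rho^{i_1/2}m^{-3/2})$. Summed over $z$ and $\mathbf i$, these terms give $O(m^{-1/2})$.

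Let $\varphi_z(y;x,x')$ be the probability that one coordinate steps from $y$ to $y+1$ while the other two sit at $x<x'$. The steps contribute $\sum_{y\in J}\Q(d_yV_y)$, where
\[
V_y=\sum_{\mathbf i}e_{\mathbf i}V_y^{\mathbf i},\qquad V_y^{\mathbf i}=\sum_{x<x'}\Big(\sum_{z\in I}\varphi_z(y;x,x')\chi_{z,i_1}\Big)\be_x\be_{x'} .
\]
Here we used that $V_y$ does not depend on $\eta_y,\eta_{y+1}$. Note also that the bracket depends only on spins to the left of $x$.

Suppose that the path visits a given triple at which $X_3$ has been displaced by $n\ge1$. Given $\xi_3$, this confines each of $\xi_1,\xi_2$ to an interval of length at most $6/n$. Hence
\[
\varphi_z(y;x,x')\le C(1+n)^{-2},\qquad n=\max(y,x')-z-i_3\ge0.
\]
The diameter $\delta$ of $\{x,x',y\}$ satisfies $\delta\le n+i_3-i_1\le4m$. Summing over $z$ gives $\sum_z\varphi_z\le C(i_3-i_1)/\delta$. For fixed $y$, at most $3\delta$ pairs $(x,x')$ have diameter $\delta$. So
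\[
\sum_{x<x'}\Big(\sum_z\varphi_z(y;x,x')\Big)^2\le C(i_3-i_1)^2\log m .
\]

For martingale differences $F_k$ and $r\ge2$ one has $\|\sum F_k\|_r^2\le(r-1)\sum\|F_k\|_r^2$ \cite{Rio}. Apply this under $\nu$, first to the sum over $x'$ and then to the sum over $x$. We get
\[
\|V_y^{\mathbf i}\|_{L^r(\nu)}\le Cr(i_3-i_1)\rho^{(i_1-1)/r}(\log m)^{1/2}.
\]
Summing over $\mathbf i$ and using \eqref{E:a2}, we find $\|V_y\|_{L^r(\Q)}\le C_1r^2(\log m)^{1/2}$ for all $r\ge2$.

Take $r=2\log\log m$ and $B=\e C_1r^2(\log m)^{1/2}\le C\ell(m)$. Then $\Q(V_y^2;|V_y|>B)\le B^2\e^{-r}\le C$. By Lemma \ref{L:d} and the Cauchy--Schwarz inequality,
\[
\sum_{y\in J}\Q|d_yV_y|\le B\sum_{y\in J}\Q|d_y|+\cD^{1/2}(Cm)^{1/2}\le Cm^{-1/2}\ell(m)+C(m\cD)^{1/2}.
\]
This completes the proof of Lemma \ref{L:key}.\qed

\section{Bounds on Exponential Moments}

\subsection{Barriers}

For real $A$ and small $\gamma\ne0$ set
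\[
m=\lceil\gamma^{-2}\rceil,\qquad \beta=\theta+(A-1)\gamma,\qquad\beta'=\theta-A\gamma,\qquad\kappa=\frac{\beta'-\beta}m=\frac{(1-2A)\gamma}m .
\]
Let $\phi$ be the continuous function that equals $\beta$ on $(-\infty,0]$, equals $\beta'$ on $[m,\infty)$, and is linear in between. The \emph{$(A,\gamma)$-barrier} is the open system with independent initial spins of densities $\pi(\phi(y))$ and an independent Poisson input of parameter $\theta+A\gamma=\beta+\gamma$. We denote its boundary data by $b'$ and its value of $Z_t$ by $Z_t'$. Define
\begin{equation}\label{E:Delta}
\Delta(\alpha)=j(\pi(\alpha))-j-v(\pi(\alpha)-p)=\tfrac12j''(pq)^2(\alpha-\theta)^2+O(|\alpha-\theta|^3).
\end{equation}

\begin{proposition}\label{P:bar}
For $|A|\le K$, small $\gamma\ne0$ and all $t\ge0$,
\begin{align}
\log\E\,\e^{\gamma Z'_t/2}&\le C+Ct\,\omega(\gamma),\label{E:b1}\\
\log\E\,\e^{\gamma Z'_t}&\ge-t\int_\beta^{\beta+\gamma}\Delta(\alpha)\,\dd\alpha-C-Ct\big(|2A-1||\gamma|^3+\gamma^4\big).\label{E:b2}
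\end{align}
\end{proposition}

\begin{proof}
Let $x=\lfloor vt\rfloor$ and $r\in\{1,2\}$. For $0\le s\le t$ define
\[
u_s(h)=\E\big[\e^{\gamma h(x,t)/r}\,\big|\,h(\cdot,s)=h\big].
\]
Then $u_s^r=\e^{\gamma h(0)}g_s(\eta)$, where $g_s>0$ depends only on the first $x$ spins. Let $\mu_s$ be the product measure with densities $\pi(\alpha_y)$, where $\alpha_y=\phi(y-vs)$. Let $\Q_s$ be the probability measure proportional to $g_s\mu_s$. We will estimate the derivative of $\log\mu_s(g_s)$.

\smallskip\noindent\emph{Step 1: $\Q_s$ satisfies (A) and (B).} By Lemma \ref{L:comp}, flipping one spin changes $\log g_s$ by at most $|\gamma|$. Since $\alpha_y=\theta+O(\gamma)$, this gives (A).

Write $u^{10}_y$ and $u_y^{01}$ for the values of $u_s$ with the indicated pattern at $(y,y+1)$, and put $\kappa_y=\alpha_{y+1}-\alpha_y$. Then
\begin{equation}\label{E:dy}
d_y=\Q_s(01\mid\text{other spins})\,\big(\e^{-\kappa_y}(u_y^{10}/u_y^{01})^r-1\big).
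\end{equation}
The pattern $10$ has the larger height. By Lemma \ref{L:comp}, $u_y^{10}-u_y^{01}$ therefore vanishes or has the sign of $\gamma$. Since $|\kappa_y|\le Cm^{-3/2}$, condition (B) follows.

\smallskip\noindent\emph{Step 2: the evolution equation.} Let $\mathcal L$ be the generator of the barrier's height. Let $L_\beta$ be the generator of the spins under Poisson input of parameter $\beta$. An input $\pm$-signal multiplies $\e^{\gamma h(0)}$ by $\e^{\mp\gamma}$, so
\[
\mathcal L\big(\e^{\gamma h(0)}g\big)=\e^{\gamma h(0)}\big(L_\beta+\psi(\beta)-\psi(\beta+\gamma)\big)g .
\]
We have $(\partial_s+\mathcal L)u_s=0$ and $(\partial_s+\mathcal L)u_s^2=\Gamma_s$, where $\Gamma_s$ is the sum over transitions of the rate times the squared increment of $u_s$. Suppose that $\mu_s(L_\beta g)=\mu_s(\Lambda_sg)$ for all local $g$. Then, for $vs\notin\Z$,
\begin{equation}\label{E:evol}
\frac{\dd}{\dd s}\log\mu_s(g_s)=\psi(\beta+\gamma)-\psi(\beta)+\mathcal E_s,
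\end{equation}
with
\[
\mathcal E_s=\Q_s(\partial_s\log\mu_s-\Lambda_s)+\mathbf 1_{r=2}\,\Q_s(\Gamma_s/u_s^2).
\]
Put $z_0=\lfloor vs\rfloor$ and $I=\{z_0,\dots,z_0+m-1\}$. The logarithmic derivative of $\mu_s$ is
\begin{equation}\label{E:dmu}
\partial_s\log\mu_s=-v\kappa\sum_{z\in I}\big(\eta_{z+1}-\pi(\alpha_{z+1})\big).
\end{equation}

To find $\Lambda_s$, work on $\{1,\dots,N\}$ and list the transitions into a configuration $\sigma$. Let $y^-$ be the last site before $y$ with spin $-\sigma(y)$, or $0$ if there is none, and note that $\alpha_0=\beta$. For each $y\le N$ there is one transition by a signal stopping at $y$, and this signal started at $y^-$. Its rate times the ratio of weights is $\lambda_{\sigma(y)}\e^{-\sigma(y)(\alpha_y-\alpha_{y^-})}$. For each sign $\epsilon$ there is also one transition by a signal leaving the system. It contributes $\lambda_\epsilon\e^{\epsilon\alpha_{y'}}$, where $y'$ is the last site with spin $-\epsilon$, or $0$. The total rate out of $\sigma$ is $\psi(\beta)+\sum_y\lambda_{\sigma(y)}$. Letting $N\to\infty$, we obtain
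\[
\Lambda_s=\psi(\beta')-\psi(\beta)+\sum_{y\ge1}\lambda_{\sigma(y)}\big(\e^{-\sigma(y)(\alpha_y-\alpha_{y^-})}-1\big).
\]

\smallskip\noindent\emph{Step 3: linearization.} Expand the exponential, using $\alpha_y-\alpha_{y^-}=\sum_{y^-\le z<y}\kappa_z$. The linear term is $-\sum_z\kappa_zw_z$. The remainder is at most $C\sum_y(\alpha_y-\alpha_{y^-})^2$. By (A), $y-y^-$ has exponential tails under $\Q_s$, so the remainder has expectation $O(m\kappa^2)=O(\gamma^4)$. Moreover,
\[
\sum_z\kappa_zw_z=\kappa\sum_{z\in I}w_z+\kappa(vs-z_0)(w_{z_0+m}-w_{z_0}).
\]
By (A), $\Q_s(w_z)=j+O(m^{-1/2})$ for every $z$, so the last term also has expectation $O(\gamma^4)$.

Now combine this with \eqref{E:dmu} and the two identities
\[
\psi(\beta')-\psi(\beta)=\int_\beta^{\beta'}j\circ\pi,\qquad
\kappa\sum_{z\in I}\pi(\alpha_{z+1})=\int_\beta^{\beta'}\pi+O(m\kappa^2).
\]
The result is
\[
\Q_s(\partial_s\log\mu_s-\Lambda_s)=\kappa\sum_{z\in I}\Q_s\big(w_z-j-v\be_{z+1}\big)-\int_\beta^{\beta'}\Delta+O(\gamma^4).
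\]

\smallskip\noindent\emph{Step 4: use of the Key Lemma.} Recall that $|\kappa|\le|2A-1||\gamma|^3$. For $r=1$, Lemma \ref{L:key} bounds the sum over $z$ by a constant. With \eqref{E:Delta} this gives
\[
\mathcal E_s\le C\big(|2A-1||\gamma|^3+\gamma^4\big).
\]

For $r=2$ we keep the term $\Gamma_s$. Given the other spins, each of the patterns $10$ and $01$ at $(y,y+1)$ has probability at least $c$. A clock at $y$ turns one of them into the other at rate $\max(\lambda_+,\lambda_-)$. So \eqref{E:dy} yields
\[
\cD\le C\,\Q_s(\Gamma_s/u_s^2)+Cm\kappa^2 .
\]
Lemma \ref{L:key} then gives
\[
\mathcal E_s\ge-C\omega(\gamma)-C\gamma^2\cD^{1/2}+c\cD\ge-C\omega(\gamma).
\]

\smallskip\noindent\emph{Step 5: integration.} At $s=t$ we have $g_t=\exp(\gamma\sum_{y\le x}\eta_y)$, and $\alpha_y=\beta$ for $y\le x$. Hence $\log\mu_t(g_t)=x\int_\beta^{\beta+\gamma}\pi$. Integrating \eqref{E:evol} and using $x=vt+O(1)$, we get
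\[
\log\mu_0(g_0)-\gamma(px-jt)=-t\int_\beta^{\beta+\gamma}\Delta+O(\gamma^2)-\int_0^t\mathcal E_s\,\dd s .
\]
For $r=1$ the left side equals $\log\E\,\e^{\gamma Z_t'}$. For $r=2$ it is at least $2\log\E\,\e^{\gamma Z'_t/2}$, by Jensen's inequality. Both claims now follow from Step 4 and \eqref{E:Delta}.
\end{proof}

\subsection{An Application to Arbitrary Boundary Data}

We first bound the boundary data $b'$ of the $(A,\gamma)$-barrier. Along each axis $b'$ has independent increments. Fix a real $a$. Per unit length, the logarithm of the exponential moment of $a\gamma b'$ is
\[
\int_{\beta'}^{\beta'+a\gamma}(\pi-p)=pq\,a(a/2-A)\gamma^2+O(|\gamma|^3)
\]
on the space axis beyond $m$, and
\[
\psi(\theta+(A-a)\gamma)-\psi(\theta+A\gamma)+a\gamma j=\psi(\theta)\,a(a/2-A)\gamma^2+O(|\gamma|^3)
\]
on the time axis. The first $m$ sites contribute $O(m\gamma^2)=O(1)$. Let $c_0=\min(pq,\psi(\theta))$. If $0<\varepsilon<c_0a(A-a/2)$ and $\gamma$ is small, the maximal inequality for positive supermartingales gives
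\begin{equation}\label{E:cone}
\PP\Big(\sup_\zeta\big[a\gamma b'(\zeta)+\varepsilon\gamma^2|\zeta|\big]>r\Big)\le C\e^{-r},
\end{equation}
with $C$ depending on $a$, $A$ and $\varepsilon$ but not on $\gamma$.

\begin{proof}[Proof of Theorem \ref{T:quench}]
For \eqref{E:up}, choose $A<0$ with $c_0(-A-1/2)>K/4$. Run the $(A,4\gamma)$-barrier with the same clocks as the given system. For either sign of $\gamma$, Lemma \ref{L:comp} gives
\[
\gamma Z_t\le\gamma Z'_t+W+|\gamma|\,\|b\|_{K|\gamma|},\qquad W=\sup_\zeta\big(K\gamma^2|\zeta|-\gamma b'(\zeta)\big).
\]
By \eqref{E:cone} with $a=-1$ and $\varepsilon=K/4$, we have $\PP(4W>r)\le C\e^{-r}$. Thus $\E\,\e^{2W}\le C$. The Cauchy--Schwarz inequality and \eqref{E:b1} now give \eqref{E:up}.

For \eqref{E:low}, use the $(A,\gamma)$-barrier with $A=1/2+\delta$ and $\delta\in(0,1/2)$. Since $\gamma j''<0$ and $A^3-(A-1)^3\ge1/4$, equation \eqref{E:Delta} gives
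\[
-\int_\beta^{\beta+\gamma}\Delta\ge\tfrac1{24}|j''|(pq)^2|\gamma|^3-C\gamma^4 .
\]
The constant in \eqref{E:b2} is uniform in $\delta$. So we can fix $\delta$ small enough that $\E\,\e^{\gamma Z_t'}\ge c\,\e^{ct|\gamma|^3}$ for small $\gamma$. With $c_1=c_0\delta/4$, Lemma \ref{L:comp} gives
\[
\gamma Z'_t\le\gamma Z_t+W+|\gamma|\,\|b\|_{c_1|\gamma|},\qquad W=\sup_\zeta\big(\gamma b'(\zeta)+c_1\gamma^2|\zeta|\big).
\]
By \eqref{E:cone} with $a=1+\delta$ and $\varepsilon=ac_1$, we have $\E\,\e^W\le C$. The variable $W$ depends only on $b'$, and $Z_t$ only on the clocks, so they are independent. Taking exponential moments proves \eqref{E:low}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:reg}]
Averaging \eqref{E:up} over $b$ gives $\E\,\e^{\gamma Z_t}\le C\e^{Ct\omega(\gamma)}$ for small $\gamma$ of either sign. Since $\omega(\gamma)\le C|\gamma|^3$, the tail bound follows from Markov's inequality with $|\gamma|=c\min((r/t)^{1/2},1)$. The choice $|\gamma|=\cV(t)^{-1/2}$ gives $t\omega(\gamma)\le C$, and hence $\E Z_t^2\le C\cV(t)$.

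Now let $j''\ne0$. By regularity there is a constant $B$ such that $t^{-1/3}\|b\|_{Kt^{-1/3}}\le B$ with probability at least $1/2$. Condition on such a $b$, and put $X=-\operatorname{sign}(j'')t^{-1/3}Z_t$. For fixed $a\ge\max(1,K/c)$ and large $t$, Theorem \ref{T:quench} gives
\[
|\E X|\le C,\qquad\E\,\e^{aX}\ge c\,\e^{ca^3-aB},\qquad\E\,\e^{4a|X|}\le C(a).
\]
Fix $a$ so large that $X'=a(X-\E X)$ satisfies $\E\,\e^{X'}\ge2$. Then
\[
1\le\E\big(\e^{X'}-1-X'\big)\le\E\big(X'^2\e^{|X'|}\big)\le\|X'\|_2\big(\E\,\e^{4|X'|}\big)^{1/2}.
\]
Hence $\Var X\ge c$, as required.
\end{proof}

\section{Fluctuations of the Push Particle and of the Interface}

\subsection{The Push Particle}

Let $x_0=\lfloor-\bar vt\rfloor$ and $x_1=x_0+\lfloor vt\rfloor=v_+t+O(1)$. Define
\[
Z_t=\bar h(x_1,t)-\bar h(x_0,0),\qquad F_t=\bar h(Y_t,t)-\bar h(x_1,t).
\]
By \eqref{E:level}, $\bar h(Y_t,t)=-p(Y_t-v_+t)$. Also $\bar h(x_0,0)=-\sum_{x_0<x\le0}\be_0(x)$. This gives the identity
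\begin{equation}\label{E:dec}
-pR_t=Z_t+F_t .
\end{equation}

\begin{proof}[Proof of Theorem \ref{T:main}(ii), (iii) and the upper bound in (iv)]
By Lemma \ref{L:Z}, the sites to the right of $x_0$ form an open system, and $Z_t$ is the variable of Section 2 for this system. Before conditioning on $\sigma_0(0)=+$, its boundary data are a centred random walk and a centred difference of Poisson processes. For large $K$, the processes $\exp(\pm2\gamma b(\zeta)-2K\gamma^2|\zeta|)$ are supermartingales along each axis. So $\PP(\gamma\|b\|_{K\gamma}>r)\le4\e^{-2r}$. The conditioning costs at most a factor $1/p$. Hence the data are regular, uniformly in $t$, and Corollary \ref{C:reg} applies to $Z_t$.

The variable $F_t$ is, up to sign, the sum of $\be_t$ between $x_1$ and $Y_t$. By part (i) and Hoeffding's maximal inequality, for any $n>0$,
\[
\PP(|F_t|\ge r)\le\PP(|Y_t-x_1|>n)+C\e^{-cr^2/n}\le C\e^{-c\min(n^2/t,\,n)}+C\e^{-cr^2/n}.
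\]
For $r\le t$, take $n=(r^2t)^{1/3}$. The bound becomes $C\exp(-c(r^4/t)^{1/3})$, and $(r^4/t)^{1/3}\ge r^{3/2}t^{-1/2}$. For $r\ge t$, the inequality $|F_t|\le|Y_t-x_1|$ gives the bound $C\e^{-cr}$. In particular $\E F_t^2\le Ct^{1/2}$. With \eqref{E:dec}, this proves (ii) and $\E R_t^2\le C\cV(t)$. The inequality $\E\Var(Y_t\mid\sigma_0)\le\E R_t^2$ holds because $Y_t-R_t$ is a function of $\sigma_0$.

Let $\mathcal G$ be generated by $\sigma_0$ and the signals crossing $(x_0,x_0+1)$. By Lemma \ref{L:Z}, the clocks to the right of $x_0$ are independent of $\mathcal G$. So $\Var(Z_t\mid\mathcal G)=\Var(Z_t\mid b)$. If $j''\ne0$, then \eqref{E:dec} and Corollary \ref{C:reg} give
\[
\big(\E\Var(Y_t\mid\sigma_0)\big)^{1/2}\ge\big(\E\Var(Y_t\mid\mathcal G)\big)^{1/2}\ge ct^{1/3}-Ct^{1/4}.
\]
This proves (iii).
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{T:main}(iv)]
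Since $j''=0$, both rates are positive. Let $f_s(\sigma_0)=\E[Y_s\mid\sigma_0]$ for $t/2\le s\le t$. By Bessel's inequality and the upper bound,
\[
\sum_{y\ne0}\Big(\E[f_s\,\be_0(y)]-q\,\mathbf 1\{-\bar vs<y<0\}\Big)^2\le\E R_s^2\le C\cV(t).
\]
Let $n=C'\cV(t)$ with $C'$ large. For large $t$ there are sites $y_1\le-\bar vs<y_2<0$, both within distance $n$ of $-\bar vs$, at which the bracket is at most $q/4$ in absolute value. Take the two such sites closest to $-\bar vs$ and put $I_s=\{y_1,\dots,y_2-1\}$. Let $\sigma^y$ denote $\sigma$ with the spins at $y$ and $y+1$ exchanged. This exchange preserves the initial law, so
\begin{equation}\label{E:infl}
\sum_{y\in I_s}\E\Big[\eta_0(y)\big(1-\eta_0(y+1)\big)\big(f_s(\sigma_0^y)-f_s(\sigma_0)\big)\Big]=\E\big[f_s\cdot(\eta_0(y_2)-\eta_0(y_1))\big]\ge\frac q2 .
\end{equation}

Consider the stochastic integral
\[
\mathcal N=\int_0^{t/2}\sum_{y\in Y_{s-}+I_{t-s}}\eta_{s-}(y)\big(1-\eta_{s-}(y+1)\big)\big(\dd N_{y,+}(s)-\lambda_+\dd s\big).
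\]
It satisfies $\E[\mathcal N\mid\sigma_0]=0$ and $\E\mathcal N^2\le Cnt$. By the Mecke formula, $\E[Y_t\mathcal N]$ is the integral of $\lambda_+$ times the integrand times the change in $Y_t$ caused by an additional ring at $(y,s)$, taken in expectation. Such a ring exchanges the spins at $y$ and $y+1$ and does not move $Y_s$. The configuration seen from the push particle is stationary \cite[Lemma 2.4]{CD}. So the Markov property and \eqref{E:infl} give $\E[Y_t\mathcal N]\ge\lambda_+qt/4$. Therefore
\[
\E\Var(Y_t\mid\sigma_0)\ge\frac{(\E[Y_t\mathcal N])^2}{\E\mathcal N^2}\ge\frac{ct}{\cV(t)} .\qedhere
\]
\end{proof}

\subsection{The Anchored Interface}

\begin{proof}[Proof of Theorem \ref{T:anch}]
Take $p=p_*$. Then $j=0$, and $j''=0$ exactly when $\lambda_+=\lambda_-$. The anchored interface is the open system $h$ with no input, started from $\mu_\infty$. With $t=L/v$, the variable $M_L-(2p_*-1)L$ has the law of $2Z_t$. Also $\Var Z_t\ge\E\Var(Z_t\mid b)$. By Corollary \ref{C:reg} it suffices to show that the boundary data are regular. They vanish on the time axis, and $b(y)=\sum_{x\le y}\be_0(x)$ on the space axis.

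Fix a small $\gamma>0$. Let $h'$ be the stationary open system with parameter $\theta+2\gamma$ and the same clocks. Put
\[
W=\sup_{0\le s\le T}\big(h'(0,T)-h'(0,s)\big),\qquad W'=\sup_{y\ge0}\big(h'(y,T)-h'(0,T)-py-K\gamma y\big).
\]
Here $\psi(\alpha)=2\sqrt{\lambda_+\lambda_-}\cosh(\alpha-\theta)$, so
\[
\log\E\,\e^{3\gamma h'(0,1)}=\psi(\theta-\gamma)-\psi(\theta+2\gamma)<0 .
\]
The maximal inequality, applied backwards from time $T$, gives $\PP(\gamma W>r)\le\e^{-3r}$. The spins of $h'$ at time $T$ are independent with density $p+O(\gamma)$. So $\PP(\gamma W'>r)\le\e^{-3r}$ as well, once $K$ is large.

Fix $N$. Since $h'(0,\cdot)$ has negative drift, the event $h'(0,T)\le-N$ has probability tending to one as $T\to\infty$. On this event, $h\le h'-h'(0,T)+W$ holds on $\{0\}\times[0,T]$ and on $\{0,\dots,N\}\times\{0\}$. Lemma \ref{L:comp} then gives
\[
\max_{y\le N}\big(h(y,T)-py-K\gamma y\big)\le W+W' .
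\]
By stationarity, the law of the left side does not depend on $T$. Letting $T\to\infty$ and then $N\to\infty$, we obtain
\[
\PP\Big(\gamma\sup_{y\ge0}\big(b(y)-K\gamma y\big)>r\Big)\le2\e^{-3r/2}.
\]
The same argument with parameter $\theta-2\gamma$ bounds $-b$. Thus $\E\exp(\gamma\|b\|_{K\gamma})\le C$, and the data are regular.
\end{proof}

\end{document}
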